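\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,indentfirst}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\st}[1]{\par\medskip\noindent\textbf{#1.}\ }
\newcommand{\pf}[1]{\par\medskip\noindent\emph{#1.}\ }
\newcommand{\epf}{\hfill$\square$\par\medskip}

\begin{document}

\title{SHARP INTEGRAL CURVATURE CONDITIONS FOR EXTENDING MEAN CURVATURE FLOW
\footnote{2020 Mathematics Subject Classification. 53E10; 35B44.
\newline\indent Keywords: Mean curvature flow, extension problem, integral
curvature, bounded mean curvature.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We first prove that a mean curvature flow of closed immersed hypersurfaces in
$\R^{n+1}$ extends past a finite time if the space-time integral of
$|H|^p|A|^q$ is finite, where $p\ge0$ and $q\ge n+1+|p-1|$. We then show that
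no other pair $p,q\geq0$ has this property. For this we construct, for every
$n\ge2$, immersed spheres that become singular while their mean curvature
stays bounded. Finally, for every $n\ge3$, we construct embedded flows with
boundary that develop an interior singularity with bounded mean curvature.
\end{abstract}

\section{Introduction}

Let $F_t:M^n\to\R^{n+1}$, $n\ge2$, $t\in[0,T)$, be smooth immersions that move
by mean curvature:
\[
\frac{\partial F}{\partial t}=-H\nu .
\]
Here $\nu$ is a unit normal and $H$ is the trace of the second fundamental
form $A$. When $M$ is closed and $T<\infty$, Huisken \cite{Hu} showed that the
flow continues past $T$ unless $|A|$ is unbounded.

Xu, Ye and Zhao \cite{XYZ} proved that a bound for $A$ in the space-time norm
$L^{n+2}$ is enough. They also proved that such a bound for $H$ is enough,
provided that $A$ is bounded below or $H>0$; see also Le and \v Se\v sum
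\cite{LS1}. Le \cite{Le} weakened the first condition to the integrability of
$|A|^{n+2}/\log(2+|A|)$. The flow also extends if $|H||A|$ is bounded
\cite{Co}, if $H$ and $\nabla H$ are bounded \cite{Vi}, or if $H$ is bounded
and $A$ satisfies a type I bound \cite{LS2}.

The extension problem asks whether a bound on $H$ alone suffices. Li and Wang
\cite{LW} proved that it does for closed embedded surfaces in $\R^3$; see also
\cite{BK}. Han \cite{Ha} treated $3\le n\le6$ under an additional bound on the
Morse index. Stolarski \cite{St} showed that some of the solutions of
Vel\'azquez \cite{Ve} are counterexamples; for closed ones see \cite{Liu}.
These are modeled on stable minimal cones, and so need $n\ge7$. Stolarski and
Su \cite{SS} recently found Lagrangian counterexamples in $\mathbb C^n$,
$n\ge3$.

We consider all the integrals
\[
I_{p,q}=\int_0^T\!\!\int_M|H|^p|A|^q\,d\mu\,dt,\qquad p,q\ge0,
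\]
and decide which of them control the flow.

\st{Theorem 1.1} \emph{Let $F_t:M^n\to\R^{n+1}$, $0\le t<T<\infty$, be a mean
curvature flow of closed immersed hypersurfaces. If $I_{p,q}<\infty$ for some
$p\ge0$ and $q\ge n+1+|p-1|$, then the flow extends past $T$.}\medskip

The case $p=0$ is Theorem 1.1 of \cite{XYZ}. Theorems 1.2 and 1.3 there follow
as well, since their hypotheses give $|A|\le C(1+|H|)$. The case $p=1$ asks
only that $|H||A|^{n+1}$ be integrable. In Section 2 we show that one may
also divide this by $\log(2+|A|)$, which strengthens Le's result.

In the other direction, the extension problem for immersed hypersurfaces has a
negative answer in every dimension.

\st{Theorem 1.2} \emph{For all integers $n\ge2$ and $k\ge2$ there is a mean
curvature flow of immersions $F_t:\mathbb S^n\to\R^{n+1}$, $0\le t<T<\infty$,
such that}\\
(1) \emph{$H$ is bounded on $\mathbb S^n\times[0,T)$, while
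$\max|A|(\cdot,t)=(T-t)^{-k+o(1)}$ as $t\to T$;}\\
(2) \emph{$\sup_t\int|H|^p|A|^q\,d\mu<\infty$ whenever $p,q\ge0$ and
$k(n+p-q)>p$;}\\
(3) \emph{the tangent flow at the singular point is a hyperplane of
multiplicity two, and the blow-up at the scale of the curvature is a
catenoid.}\medskip

So the convexity hypotheses in \cite{XYZ} cannot be removed, for any $n\ge2$
and any $L^\alpha$ norm of $H$. Neither can embeddedness be removed from
\cite{LW}. Ilmanen \cite[Open Problem 2]{Il} asked whether the rescalings of
an immersed flow in $\R^3$ converge smoothly to the tangent flow. By (3), they
need not.

For $n\ge3$, embeddedness does not prevent such singularities locally.

\st{Theorem 1.3} \emph{Let $n\ge3$ and $0<\varepsilon<1$. There are $r_0,T>0$
and a mean curvature flow of smooth compact embedded hypersurfaces with
boundary
\[
M_t=\{(x,y)\in\R^2\times\R^{n-1}:\ |x|\le r_0,\ |y|=f(|x|,t)\},\qquad 0\le t<T,
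\]
such that, with $\lambda=e^{-1/(T-t)}$,}\\
(1) \emph{$|H|\le\lambda^{1-\varepsilon}$ and
$\lambda^{-1}\le\max|A|\le C\lambda^{-1}$;}\\
(2) \emph{$\sup_t\int|H|^p|A|^q\,d\mu<\infty$ whenever $p,q\geq0$ and
$q<n+(1-\varepsilon)p$;}\\
(3) \emph{as $t\to T$, $M_t$ converges to the minimal cone
$|y|=\sqrt{n-2}\,|x|$, smoothly away from the origin and up to the boundary.
This cone, with multiplicity one, is the tangent flow at the origin.}\medskip

For $3\le n\le6$ the cone is unstable. Thus the local form of the extension
conjecture for embedded flows fails in these dimensions. So does the local
form of Ilmanen's conjecture \cite[Open Problem 3]{Il} that their tangent
flows are smooth. The boundary in Theorem 1.3 moves, and we do not settle
these conjectures for \emph{closed} embedded hypersurfaces.

\st{Example} On a round sphere that shrinks to a point at time $T$, the
integral $\int|H|^p|A|^qd\mu$ is a constant times $(T-t)^{(n-p-q)/2}$. Hence
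$I_{p,q}<\infty$ if $q<n+2-p$. If $q<n+p$, then $I_{p,q}<\infty$ for the flow
of Theorem 1.2 with $k$ large. Since $\max\{n+2-p,\,n+p\}=n+1+|p-1|$, we
obtain the following.

\st{Corollary 1.4} \emph{Let $n\ge2$ and $p,q\ge0$. The condition
$I_{p,q}<\infty$ implies extension for all closed immersed flows in $\R^{n+1}$
if and only if $q\ge n+1+|p-1|$.}

\section{Mean curvature flow with finite mixed curvature integral}

In this section we prove Theorem 1.1 in a weighted form. As in \cite{XYZ}, we
rescale at points of maximal curvature. The gain comes from the fact that
$\partial_tA$ is linear in $H$.

\st{Theorem 2.1} \emph{Let $p\ge1$, and let $\omega$ be a positive continuous
nonincreasing function on $[0,\infty)$ with
$\int_1^\infty\omega(s)\,ds/s=\infty$. A closed flow on a finite interval
$[0,T)$ extends past $T$ if
\[
e(t)=\int_M|H|^p|A|^{n+p}\omega(|A|)^p\,d\mu
\]
is integrable on $[0,T)$.}

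\pf{Proof} Suppose that the locally Lipschitz function
$Q(t)=\max_{M\times[0,t]}|A|$ tends to infinity. Choose $t_1$ with
$t_1Q(t_1)^2\ge1$. Let $t>t_1$ be a time at which $Q'(t)$ exists and is
positive. Then $Q(t)=|A|(x,t)$ for some $x$. Since $|A|(x,s)\le Q(s)$ for
$s<t$, and $\partial_th^i_j=\nabla^i\nabla_jH+Hh^i_lh^l_j$, we have
\begin{equation}\label{Q}
Q'(t)\le\partial_t|A|(x,t)\le\big(|\nabla^2H|+|H||A|^2\big)(x,t).
\end{equation}

Rescale so that $Q(t)=1$. Then $|A|\le1$ on $M\times[t-1,t]$, and the interior
estimates of \cite{EH} bound all derivatives of $A$ on $M\times[t-\frac12,t]$.
So there is $c_0=c_0(n)>0$ such that $|A|\ge\frac12$ on
$P=B_{g(t)}(x,c_0)\times[t-c_0,t]$. Moreover, in graph coordinates at time
$t$, the linear equation $\partial_tH=\Delta H+|A|^2H$ is uniformly parabolic
on $P$, and its coefficients are bounded in every $C^l$. Interior estimates
bound the right side of \eqref{Q} by $C\|H\|_{L^p(P)}$. Scaling back and using
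$Q(t)/2\le|A|\le Q(t)$ on $P$, we get
\begin{equation}\label{Q2}
\Big(\frac{\omega(Q)Q'}{Q}\Big)^p(t)\le CQ(t)^2\int_{t-c_0Q(t)^{-2}}^te(s)\,ds .
\end{equation}

Every $s$ in this interval satisfies $Q(t)/2\le Q(s)\le Q(t)$. So a given $s$
occurs in \eqref{Q2} only for $t\in[s,s+c_0Q(s)^{-2}]$, and then
$Q(t)^2\le4Q(s)^2$. By Fubini's theorem,
\[
\int_{t_1}^T\Big(\frac{\omega(Q)Q'}{Q}\Big)^pdt\le C\int_0^Te(s)\,ds<\infty .
\]
H\"older's inequality now gives $\int_{Q(t_1)}^\infty\omega(s)\,ds/s<\infty$,
a contradiction.\epf

\pf{Proof of Theorem 1.1} The area decreases, so the space-time volume is
finite. Recall that $|H|\le\sqrt n|A|$. If $p\ge1$, then $q\ge n+p$, so
$|H|^p|A|^{n+p}\le C+|H|^p|A|^q$. If $p<1$, then $q\ge n+2-p$, so
$|H||A|^{n+1}\le C(1+|H|^p|A|^q)$. In both cases Theorem 2.1 applies with
$\omega=1$.\epf

\section{Immersed mean curvature flow with bounded mean curvature}

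In this section we prove Theorem 1.2. We join two sheets $z=\pm u$ by a small
catenoid, where $u$ is close to a caloric polynomial. The sheets cross, so
their separation at the origin can tend to zero, and the catenoid shrinks with
it. A similar mechanism was described for the critical semilinear heat
equation in \cite{FHV}. We remove the unstable modes by Wa\.zewski's
topological method, as in \cite{Ve}. The use of blow-up and Liouville theorems
to estimate $H$ follows \cite{St} and \cite{BKa}.

Write $X=(x,z)\in\R^n\times\R$ and $r=|x|$. All hypersurfaces in this section
are invariant under $O(n)$ and under $z\mapsto-z$. The profile curve has
arclength $s$ and tangent $(r_s,z_s)=(\cos\theta,\sin\theta)$. At $s=0$, which
we call the \emph{waist}, we have $(r,z,\theta)=(a,0,\pi/2)$. We put
$\nu=(-\sin\theta,\cos\theta)$ and
\[
V=-H=\theta_s+(n-1)\frac{\sin\theta}{r}.
\]
The function $V$ is even in $s$. Along the flow,
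$\partial_tV=\Delta V+|A|^2V$ and $\dot a=-V|_{s=0}$.

The catenoid with $a=1$ is $z=\pm c(r)$, where
$c(r)=\int_1^r(\rho^{2n-2}-1)^{-1/2}d\rho$. The function $c$ grows
logarithmically if $n=2$ and is bounded if $n\ge3$. In both cases
$c(yr)/c(r)\to1$ as $r\to\infty$, for every $y>0$.

\st{Lemma 3.1} \emph{Suppose that $a<r_0$ and $|V|\le1/(2r_0)$. Then the
component of $\{r\le r_0\}$ in $M$ that contains the waist is a double graph
$z=\pm u(r)$, $a\le r\le r_0$. On it, with $\bar V(r)=\max_{[a,r]}|V|$ and
$C=C(n)$,}
\begin{gather}
\big|\sin\theta-(a/r)^{n-1}\big|\le(r-a)\bar V,\qquad
\cos^2\theta\ge\frac{r-a}{2r},\qquad |X|\le Cr,\label{n1}\\
|u-a\,c(r/a)|\le Cr^2\bar V,\qquad |A|\le C(a^{n-1}r^{-n}+\bar V).\label{n2}
\end{gather}

\pf{Proof} Since $\theta_s(0)<0$, we have $\cos\theta>0$ for small $s>0$. As
long as this holds, $(r^{n-1}\sin\theta)_r=r^{n-1}V$, that is,
\begin{equation}\label{flux}
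\sin\theta=r^{1-n}\Big(a^{n-1}+\int_a^r\rho^{n-1}V\,d\rho\Big).
\end{equation}
This gives the first inequality. It follows that every number between
$\sin\theta$ and $(a/r)^{n-1}$ has modulus at most $1-(r-a)/(2r)$. This gives
the second inequality, so the graph continues up to $r_0$. Since
$u_r=\tan\theta$, we also get $|u|\le Cr$ and, by the mean value theorem,
$|u_r-c'(r/a)|\le Cr^{3/2}(r-a)^{-1/2}\bar V$. Integration gives the first
part of \eqref{n2}. The second part holds because the principal curvatures are
$\sin\theta/r$ and $V-(n-1)\sin\theta/r$.\epf

Let $L=\Delta+|A|^2$ on the catenoid, where $|A|^2=n(n-1)r^{-2n}$. The Jacobi
field
\[
Z=\langle X,\nu\rangle=-r^{2-n}+c(r)\sqrt{1-r^{2-2n}}
\]
increases with $r$ from $-1$ to $c(\infty)$. As $Z$ has a compact nodal domain
and $|A|\to0$ at infinity, the top of the spectrum of $L$ is an eigenvalue
$\mu_1>0$. Its eigenfunction $\phi(s)$ is positive and even, and
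$\phi_s/\phi\to-\sqrt{\mu_1}$ as $s\to\infty$. We normalize $\phi=1$ at the
waist. On $s>0$, the function
$(r^{n-1}\phi_s)_s=r^{n-1}(\mu_1-|A|^2)\phi$ is first negative and then
positive. Hence $\phi_s<0$ there, and $\phi\le1$. We also regard $\phi$ as a
smooth function of $r\in[1,\infty)$.

\st{Lemma 3.2} \emph{Let $V(s,t)$, $t\le0$, be a bounded solution of $V_t=LV$
on the catenoid that is even in $s$. If $n\ge3$, assume also that $V\to0$ as
$s\to\infty$, uniformly in $t$. Then $V$ is a constant multiple of
$e^{\mu_1t}\phi$.}

\pf{Proof} The functions $g=(V/\phi)_s$ and $g_0=(Z/\phi)_s$ vanish at $s=0$
and solve
\[
g_t=g_{ss}+(bg)_s+\mu_1g,\qquad b=(n-1)r_s/r+2\phi_s/\phi .
\]
The function $r^{n-1}\phi^2g_0$ vanishes at $0$ and at $\infty$. Its
derivative $-\mu_1r^{n-1}\phi Z$ is first positive and then negative. So
$g_0>0$ for $s>0$, and $g_0'(0)>0$. Moreover
$\phi g_0\to\sqrt{\mu_1}\,c(\infty)$, which is infinite if $n=2$. By interior
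estimates, $\phi g=V_s-V\phi_s/\phi$ is bounded, and it tends to $0$ if
$n\ge3$. Thus $g/g_0$ is bounded and tends to $0$ as $s\to\infty$, uniformly
in $t$.

Suppose that $S=\sup g/g_0>0$. After translating in time and passing to a
limit, we may assume that the nonnegative solution $Sg_0-g$ either vanishes at
a point with $s>0$, or has zero $s$-derivative at a point with $s=0$. But it
is positive for large $s$ at all times. This contradicts the strong maximum
principle or Hopf's lemma. The same argument applies to $-V$. So $g=0$, and
the lemma follows.\epf

\st{The initial hypersurfaces} Fix $k\ge2$. We work on the time interval
$[-\tau_0,0)$ and write $\tau=-t$. Below, $K$ is a large number, and $\tau_0$
is always taken small depending on $K$. Constants $C$ depend only on $n$ and
$k$. Constants $C_K$ may also depend on $K$.

Let $P_j$ be the even polynomial of degree $2j$ with $P_j(0)=1$ for which
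$\tau^jP_j(|x|/\sqrt\tau)$ solves the heat equation on $\R^n$. Put
$\epsilon=1/(8k)$. For $\xi=(\xi_0,\dots,\xi_k)\in[-2,2]^{k+1}$, let
\[
P=P_k+\epsilon\sum_{j<k}\xi_jP_j,\qquad U(r)=\tau_0^kP(r/\sqrt{\tau_0}).
\]
Then $\frac12\le P(0)\le\frac32$. Let $a_0\le C\tau_0^k$ be the small root of
$a_0\,c(\sqrt{\tau_0}/a_0)=U(0)$. Take the profile curve with $a=a_0$ and
\begin{equation}\label{V0}
V=\Delta_{\R^n}U(r)+K\tau_0^{k-1}\xi_k\,\phi(r/a_0).
\end{equation}
It solves a regular ODE in $s$, so it is smooth across the waist. There is
$r_1=r_1(n,k)\le\frac1{12}$ such that $|V|\le2$ for $r\le3r_1$. So Lemma 3.1
applies up to this radius.

Multiply $u$ by a fixed cutoff function that equals $1$ for $r\le2r_1$ and $0$
near $3r_1$. Continue the curve smoothly from $(3r_1,0)$ by a fixed arc in
$\{r>0,\ |X|\ge3r_1\}$ that ends on the axis and is horizontal near its end.
Reflection and rotation give an immersed sphere that depends continuously on
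$\xi$ in $C^\infty$.

For fixed $K$, and uniformly in $\xi$, we claim that
\begin{equation}\label{init}
\tau_0^{-k}u(\sqrt{\tau_0}\,y)-P(y)\to0\quad\text{in }C^\infty_{\rm loc}(0,\infty)
\quad\text{as }\tau_0\to0 .
\end{equation}
Indeed, for $r$ comparable to $\sqrt{\tau_0}$, \eqref{flux} gives
$\sin\theta=U'+O((a_0/r)^{n-1})$, with the corresponding bounds for
derivatives. Also $(a_0/\sqrt{\tau_0})^{n-1}=o(\tau_0^{k-1/2})$ by the choice
of $a_0$. So all derivatives of the difference in \eqref{init} tend to zero.
By \eqref{n2}, the difference itself is at most $C_Ky^2+o(1)$ for fixed
$y\le1$. Letting $y\to0$ proves the claim.

By \eqref{n2} there is $\Lambda=\Lambda(n,k)\ge2$ such that initially
$|A|\le\Lambda$ outside the part $r\le\sqrt{\tau_0}$ of the double graph. Put
$r_0=\min\{r_1,1/(8n\Lambda)\}$. At any time, the \emph{neck} is the component
in Lemma 3.1, and the \emph{core} is the part $r\le\sqrt\tau$ of the neck.

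\st{Controlled flows} Define $\beta_0(t),\dots,\beta_k(t)$ by interpolation:
\[
u(l\sqrt\tau,t)=\sum_{j=0}^k\beta_j(t)P_j(l),\qquad l=1,\dots,k+1 .
\]
Put $\beta=\beta_k$, $m=\beta/\tau$, $w=V|_{s=0}$, and
\[
\Xi=(\Xi_0,\dots,\Xi_k)=\Big(\frac{\beta_0}{\epsilon\beta},\dots,
\frac{\beta_{k-1}}{\epsilon\beta},\frac{w}{Km}\Big).
\]
We call the flow \emph{controlled} on $[-\tau_0,t_1]$ if it is smooth there
and satisfies\smallskip

(a) $|V|\le4n\Lambda$ on $M$, and $a\le\tau$;

(b) $0<\beta\le\tau^{k-1/4}$ and $|\tau\dot\beta/\beta+k|\le\frac14$;

(c) $|V|\le K^2m(1+|X|/\sqrt\tau)^{2k-1}$ on $M$;

(d) $|V|\le3Km$ on the part $r\le2a$ of the neck;

(e) $|\Xi|_\infty\le1$.\smallskip

\noindent By (a), Lemma 3.1 applies, so the $\beta_j$ are defined. We allow
time intervals to reduce to a point, also in the limits below. Time
derivatives are then those given by the equations.

At $t=-\tau_0$, \eqref{init} gives $\beta=(1+o(1))\tau_0^k$ and
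$\tau\dot\beta/\beta=-k+o(1)$. Condition (c) holds with $CK$ in place of
$K^2$. This follows from \eqref{V0} on the part $r\le2r_1$ of the double
graph. Elsewhere $V$ is bounded and
$m(|X|/\sqrt{\tau_0})^{2k-1}\ge\tau_0^{-1/2}/C$. So for large $K$ and all
$\xi$, conditions (a)--(d) hold strictly at $t=-\tau_0$, and
\begin{equation}\label{Xi}
|\Xi(-\tau_0)-\xi|_\infty\le\tfrac12 .
\end{equation}

The next three lemmas improve (a)--(d).

\st{Lemma 3.3} \emph{Fix $K$ and $0<\delta<R$. Uniformly over controlled
flows, as $\tau\to0$,
\begin{equation}\label{modes}
\tau\dot\beta_j=-j\beta_j+o(\beta),\qquad 0\le j\le k .
\end{equation}
Moreover, for small $\tau$,
\begin{equation}\label{match}
\tfrac12\beta\le a\,c(\sqrt\tau/a)\le2\beta,
\end{equation}
and $|V|\le C(n,k,R)\,m$ on the part $\delta\sqrt\tau\le r\le R\sqrt\tau$ of
the neck.}

\pf{Proof} By (e), $|u(\sqrt\tau,t)|\le C\beta$. So (c) and \eqref{n2} give
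$a\,c(\sqrt\tau/a)\le C_K\beta$, and in particular $a\le C_K\beta$. Using
\eqref{n2} again, we get $|u|\le C_K\beta(1+r/\sqrt\tau)^{2k+1}$ on the neck.

Take any sequence of flows, controlled up to times $-\tau_i\to0$. The values
of $\tau_0$ and $\xi$ may depend on $i$. Put
\[
U_i(y,\sigma)=\frac{u(\sqrt{\tau_i}\,y,\tau_i\sigma)}{\beta(-\tau_i)},\qquad
-\tau_0/\tau_i\le\sigma\le-1 .
\]
By (b), $\beta(\tau_i\sigma)\le|\sigma|^{k+1/4}\beta(-\tau_i)$. Hence
\begin{equation}\label{growth}
|U_i|\le C_K\big(y+\sqrt{|\sigma|}\big)^{2k+1}.
\end{equation}
The equation of a graph reads
\[
\partial_\sigma U_i=\frac{\partial_y^2U_i}{1+\eta_i^2(\partial_yU_i)^2}
+\frac{n-1}{y}\partial_yU_i,\qquad
\eta_i=\frac{\beta(-\tau_i)}{\sqrt{\tau_i}}\to0 .
\]
By \eqref{n1} and (c), $\partial_yU_i$ and $\partial_\sigma U_i$ are locally
bounded on $\{y>0\}$. Hence so is $\partial_y^2U_i$. By Schauder estimates a
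subsequence converges smoothly on compact subsets of $\{y>0\}$. By
\eqref{init}, this holds up to the initial time if $\tau_0/\tau_i$ stays
bounded.

The limit $U_\infty$ is a radial solution of the heat equation on
$\R^n\setminus\{0\}$ and satisfies \eqref{growth}. Since $n\ge2$, the
singularity at the origin is removable. If $U_\infty$ is ancient,
\eqref{growth} makes it a caloric polynomial of parabolic degree at most
$2k+1$. Otherwise its initial value is an even polynomial of degree at most
$2k$, and solutions of polynomial growth are unique. In both cases
\[
U_\infty=\sum_{j=0}^kc_j|\sigma|^jP_j\big(y/\sqrt{|\sigma|}\big),\qquad
c_j=\lim_i\frac{\beta_j(-\tau_i)}{\beta(-\tau_i)} .
\]
Here $c_k=1$, and $|c_j|\le\epsilon$ for $j<k$. Smooth convergence gives
\eqref{modes} and the bound for $V=u_t\cos\theta$.

Finally, by \eqref{n2},
$|U_i(y,-1)-a\,c(y\sqrt{\tau_i}/a)/\beta|\le C_Ky^2$ for fixed $y\le1$. Let
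$i\to\infty$ and then $y\to0$. We find that $a\,c(\sqrt{\tau_i}/a)/\beta$
tends to $\sum c_j\in[\frac78,\frac98]$. This proves \eqref{match}.\epf

\st{Lemma 3.4} \emph{Let $\gamma=0$ if $n=2$, and $\gamma=\frac12$ if $n\ge3$.
A controlled flow satisfies}
\begin{align}
|V|&\le Cm\big(1+K(a/r)^\gamma\big)&&\text{\emph{on the core}},\label{core}\\
|A|&\le2\Lambda&&\text{\emph{outside the core}},\label{out}\\
|V|&\le CKm(1+|X|/\sqrt\tau)^{2k-1}&&\text{\emph{on }}M.\label{far}
\end{align}

\pf{Proof} Let $\delta^2=1/(16k)$. By (d) and Lemma 3.3, it is enough to prove
\eqref{core} for $2a\le r\le\delta\sqrt\tau$. There $\cos\theta\ge\frac12$,
and $v=u_t=V/\cos\theta$ solves
\[
v_t=\mathcal Lv:=\cos^2\theta\,v_{rr}+\Big(\frac{n-1}r+(\cos^2\theta)_r\Big)v_r .
\]
We have $r(\cos^2\theta)_r=2(n-1)\sin^2\theta-2rV\sin\theta\ge-\frac14$. Hence
$\mathcal Lr^2\ge1$, and $\mathcal Lr^{-1/2}\le-\frac18r^{-5/2}$ if $n\ge3$.
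Put
\[
B_1=m\Big(2-\frac{r^2}{\delta^2\tau}\Big),\qquad B_2=m(\beta/r)^{1/2}.
\]
By (b), $\partial_tB_1\ge-(2k+1)m/\tau$ and $\partial_tB_2\ge-2kB_2/\tau$. So
$B_1$ is a supersolution, and so is $B_2$ if $n\ge3$.

We have $|v|\le6Km$ at $r=2a$, and $|v|\le Cm$ at $r=\delta\sqrt\tau$.
Initially $|v|\le Cm(1+K(a/r)^{1/2})$, by \eqref{V0}. If $n\ge3$, then $a$ and
$\beta$ are comparable, by \eqref{match}. The maximum principle gives
$|v|\le CKB_1$ if $n=2$, and $|v|\le C(B_1+KB_2)$ if $n\ge3$. This proves
\eqref{core}.

On the boundary of the core, \eqref{n2}, \eqref{match} and \eqref{core} give
$|A|\le C(a/\tau+Km)\le CKm\le1$, because $m\le\tau^{3/4}$. Now \eqref{out}
follows, for small $\tau_0$, from $(\partial_t-\Delta)|A|^2\le2|A|^4$ and the
maximum principle.

By (a), no point moves farther than $4n\Lambda\tau_0\le r_0/4$. So a point
with $|X|\le r_0/4$ comes from the part $r\le r_0/2$ of the initial neck. That
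part is connected and stays in $\{r\le r_0\}$, so the point lies on the neck.
Thus, for fixed $R$, \eqref{core} and Lemma 3.3 give $|V|\le C(n,k,R)Km$
wherever $|X|\le R\sqrt\tau$.

Let $B_3=m(|X|/\sqrt\tau)^{2k-1}$. Outside the core, (b) and \eqref{out} give
\[
(\partial_t-\Delta-|A|^2)B_3\ge\Big(\frac1{4\tau}-\frac C{|X|^2}-4\Lambda^2\Big)B_3 .
\]
Choose $R=R(n,k)$ so large that the region $|X|\ge R\sqrt\tau$ misses the core
and the right side is positive on it. On the parabolic boundary of this region
we have $|V|\le CKB_3$. The maximum principle gives \eqref{far}.\epf

\st{Lemma 3.5} \emph{Let $\eta>0$. If $K$ is large, and $\tau_0$ is small
depending on $K$, then a controlled flow satisfies}
\[
|V-w\,\phi(r/a)|\le\eta Km\ \text{ \emph{on the part $r\le2a$ of the neck}},\qquad
|a^2\dot w-\mu_1w|\le\eta Km .
\]

\pf{Proof} Otherwise there are flows with $K_i\to\infty$ that violate the
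conclusion at times $t_i$. We may take their $\tau_0$ tending to zero so fast
that Lemma 3.4 holds. Translate $t_i$ to $0$ and dilate parabolically by
$1/a(t_i)$.

Since $\dot a$ is bounded and $a\le\tau$, the quantities $a$, $\tau$ and $m$
change by factors $1+o(1)$ on bounded intervals of rescaled time. By Lemma 3.1
the rescaled cores have bounded curvature and converge to the static catenoid.
The convergence is locally smooth by interior estimates. This holds up to the
initial time, since by \eqref{V0} the rescaled initial curves converge
smoothly.

By \eqref{core}, a subsequence of $V/(K_im(t_i))$ converges locally smoothly
to an even solution $V_\infty$ of $V_t=LV$ with $|V_\infty|\le Cr^{-\gamma}$.
If $V_\infty$ is ancient, it is a multiple of $e^{\mu_1t}\phi$ by Lemma 3.2.
Otherwise its initial value is a multiple of $\phi$, by \eqref{V0}, and
uniqueness of bounded solutions gives the same conclusion. So both
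inequalities hold at $t_i$ for large $i$, a contradiction.\epf

\pf{Proof of Theorem 1.2} Take $\eta=\min\{1,\mu_1/2\}$. Fix $K$ large, and
then $\tau_0$ small. On a controlled interval, (a)--(d) hold strictly. For (a)
use \eqref{match}, \eqref{core} and \eqref{out}. For (b) use \eqref{modes} and
integrate. For (c) use \eqref{far}, and for (d) use Lemma 3.5.

By (b) and \eqref{match}, $a$ has a positive lower bound as long as $t$ stays
away from $0$. By \eqref{n2} and \eqref{out},
\begin{equation}\label{A}
1/a\le\max|A|\le C/a .
\end{equation}
So, before time $0$, the flow remains smooth and controlled as long as (e)
holds. Furthermore, \eqref{modes} and Lemma 3.5 give
\[
\tau\dot\Xi_j=(k-j)\Xi_j+o(1)\quad(j<k),\qquad
|a^2\dot\Xi_k-\mu_1\Xi_k|\le\eta+Ca^2/\tau .
\]
Thus $\Xi_j\dot\Xi_j>0$ whenever the flow is controlled and $|\Xi_j|=1$.

Suppose that no $\xi$ gives a flow controlled on all of $[-\tau_0,0)$. Then
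for each $\xi$ there is a first time $t(\xi)\in[-\tau_0,0)$ with
$|\Xi|_\infty\ge1$. This time is continuous in $\xi$, by the transversality
just proved and continuous dependence on the initial data. So
$\xi\mapsto\Xi(t(\xi))$ is a continuous map from $[-2,2]^{k+1}$ to
$\R^{k+1}\setminus\{0\}$. By \eqref{Xi}, on the boundary of the cube we have
$t(\xi)=-\tau_0$, and the map is within $\frac12$ of the identity. It
therefore has degree one about $0$ and must vanish somewhere, a contradiction.

Hence some flow is controlled on $[-\tau_0,0)$. Its mean curvature is bounded,
by (a). From \eqref{modes} we get $\beta=\tau^{k+o(1)}$, and then
$a=\tau^{k+o(1)}$ by \eqref{match}. With \eqref{A} this proves (1). Lemma 3.1
gives (3), since all points near the origin lie on the neck.

For (2), note first that $|H|^p|A|^q$ is bounded outside the core. On the
core,
\[
|H|\le\tau^{k-1+o(1)},\qquad |A|\le C(a^{n-1}r^{-n}+1),\qquad
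d\mu\le Cr^{n-1/2}(r-a)^{-1/2}dr .
\]
Hence $\int|A|^qd\mu\le Ca^{n-q}$ for $q\ge n$. The case $q=n$ proves (2) for
all $q\le n$. For $q>n$ we get
$\int|H|^p|A|^qd\mu\le C+\tau^{k(n+p-q)-p+o(1)}$, which is bounded. A
translation in time completes the proof.\epf

\section{Embedded mean curvature flow with bounded mean curvature}

In this section we prove Theorem 1.3. Again the singular time is $0$, so
$\lambda=e^{1/t}$. With $\kappa=\sqrt{n-2}$ and $r=|x|$, the flow equation is
\begin{equation}\label{f}
f_t=\frac{f_{rr}}{1+f_r^2}+\frac{f_r}r-\frac{\kappa^2}f .
\end{equation}
We prescribe $f(0,t)=\lambda(t)$ and $f_r(0,t)=0$, and solve in the direction
of $r$. This is the idea of Tychonoff's example for the heat equation. We use
norms with a shrinking radius of analyticity, as in the abstract
Cauchy--Kovalevskaya theorem \cite{Ni}. The point is to reach a radius $r_0$
that does not depend on $t$.

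The stationary solution is classical (compare \cite{Al}). We include a proof
of what we need.

\st{Lemma 4.1} \emph{The stationary solution $\Phi(\rho)$ of \eqref{f} with
$\Phi(0)=1$ and $\Phi'(0)=0$ is increasing and exists for all $\rho\ge0$. Both
$\Phi/\rho$ and $\Phi'$ tend to $\kappa$ as $\rho\to\infty$.}

\pf{Proof} We have $\Phi''=(1+\Phi'^2)(\kappa^2/\Phi-\Phi'/\rho)$. This
preserves the inequalities $0<\Phi'\le\kappa^2\rho$, so $\Phi$ is global. Put
$\psi=\arctan(\Phi/\rho)$ and $\alpha=\arctan\Phi'-\psi$. Use the parameter
whose differential is the arclength element divided by $\sqrt{\rho^2+\Phi^2}$.
Then
\[
\dot\psi=\sin\alpha,\qquad
\dot\alpha=(\kappa^2\cot\psi-\tan\psi)\cos\alpha-n\sin\alpha .
\]
The function $\log(\cos\psi\,\sin^{n-2}\psi\,\cos\alpha)$ has derivative
$n\sin^2\alpha/\cos\alpha\ge0$. So the forward orbit stays in a compact subset
of $(0,\frac\pi2)\times(-\frac\pi2,\frac\pi2)$. By LaSalle's principle it
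tends to the equilibrium $\alpha=0$, $\tan\psi=\kappa$.\epf

For a power series $Y=\sum Y_jz^j$, put $\|Y\|=\sum|Y_j|R^j$. For vectors we
add the norms of the components. This is a Banach algebra norm, so analytic
functions act on small series as Lipschitz maps. Suppose that $Y$ depends on a
real variable and $Y'+bY=h$, where the scalar $b$ does not depend on $z$. If
$R$ is a decreasing function of that variable, then
\begin{equation}\label{basic}
\|Y\|'+({\rm Re}\,b)\|Y\|+|R'|\,\|Y_z\|\le\|h\| .
\end{equation}
This follows by differentiating each $|Y_j|R^j$ and summing. We use it only in
integrated form.

\pf{Proof of Theorem 1.3} For large $\sigma$ we first solve near the time
$-1/\sigma$. Write
\[
t=-\frac1{\sigma(1+z)},\qquad\lambda=e^{-\sigma(1+z)},\qquad
\partial_t=\sigma(1+z)^2\partial_z .
\]
The unknowns are power series in $z$ whose coefficients are continuous real
functions. Small constants $\eta\le\frac1{12}$ and $\delta$, and then large
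constants $\rho_0,D,L$, will be chosen in this order. They do not depend on
$\sigma$.

\medskip\noindent\emph{Step 1: the region $r\le\rho_0\lambda$.} Put
$f=\lambda\Psi(\rho,z)$ with $\rho=r/\lambda$, and
$S=\Psi_\rho/\sqrt{1+\Psi_\rho^2}$. Then \eqref{f} becomes
\begin{equation}\label{inner}
\Psi_\rho=\frac S{\sqrt{1-S^2}},\qquad
S_\rho+\frac S\rho=\sqrt{1-S^2}\Big(\frac{\kappa^2}\Psi
+\chi\,\big(\sigma^{-1}\Psi_z-\Psi+\rho\Psi_\rho\big)\Big),
\end{equation}
where $\chi=\sigma^2(1+z)^2\lambda^2$. Take $R=\eta(3-\rho/\rho_0)\le\frac14$.
Then $\|\chi\|\le e^{-\sigma}$ for large $\sigma$.

Let $Y$ be the difference between $(\Psi,S)$ and the corresponding pair for
$\Phi$. The system has the form $Y_\rho+(0,Y_2/\rho)=h(Y)$, $Y(0)=0$. Here
$\|h(0)\|\le Ce^{-\sigma}$ and, for small $Y$ and $\tilde Y$,
\[
\|h(Y)-h(\tilde Y)\|\le C\|Y-\tilde Y\|
+Ce^{-\sigma}\big(\|Y_z-\tilde Y_z\|+\|\tilde Y_z\|\,\|Y-\tilde Y\|\big),
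\]
with $C=C(n,\rho_0)$. Use the norm
\[
\sup e^{-D_0\rho}\|Y\|+\int_0^{\rho_0}e^{-D_0\rho}\big(D_0\|Y\|+|R'|\,\|Y_z\|\big)d\rho .
\]
By \eqref{basic}, the solution of the linear problem with a given right side
$h$ has norm at most $2\int e^{-D_0\rho}\|h\|\,d\rho$. Take $D_0$ large
depending on $\rho_0$, and then $\sigma$ large. Solving the linear problem
with right side $h(Y)$ is then a contraction of a small ball. Its fixed point
solves \eqref{inner} on $[0,\rho_0]$, and $\|Y\|=O(e^{-\sigma})$.

\medskip\noindent\emph{Step 2: the region $r\ge\rho_0\lambda$.} Put
$f=r(\kappa+w)$ and $W=(W_1,W_2)=(w,rw_r)$. Then \eqref{f} becomes
\[
r\partial_rW=BW+\big(0,\ N(W)+G(W)r^2w_t\big),\qquad
B=\begin{pmatrix}0&1\\-2(n-1)&-n\end{pmatrix}.
\]
Here $G=1+(\kappa+W_1+W_2)^2$, and $N$ is analytic near $0$ with
$N(W)=O(|W|^2)$. For $n\ge3$ the eigenvalues of $B$ are distinct and have real
part at most $-\frac32$. We compute $\|W\|$ in an eigenbasis of $B$.

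Introduce the coordinate $\zeta\in[0,\sigma-L]$ by
\[
r=\rho_0e^{-\ell(1+z)},\qquad\ell=\sigma-\zeta .
\]
Then $\zeta=0$ corresponds to $r=\rho_0\lambda$. In the coordinates
$(\zeta,z)$ we have $w_t=\sigma(1+z)^2(w_z+\ell W_2)$. So the system is
\begin{gather}
W_\zeta=(1+z)BW+(0,h),\label{outer}\\
h=h(W)=(1+z)N(W)+\sigma r^2(1+z)^3G(W)(w_z+\ell W_2).\notag
\end{gather}
Its initial value is $(\Psi/\rho-\kappa,\ \Psi_\rho-\Psi/\rho)$ at
$\rho=\rho_0$. Take $R(0)=2\eta$ and $R'=-e^{-\ell/4}$. Then $R\ge\eta$ for
large $L$. Put
\[
\Gamma=\sigma e^{-\ell/2},\qquad E=\|W\|+\Gamma\|w\|,\qquad
E_1=e^{-\ell/4}\Gamma\|w_z\|,\qquad
J=\exp\Big(\zeta-D\int_0^\zeta\Gamma\Big).
\]
If $4De^{-L/2}\le\varepsilon$, then $D\int\Gamma\le\varepsilon\sigma/2$. The
function $\log J$ is concave and vanishes at $0$. For large $\sigma$ it is
positive at $\sigma-L$. Hence
\begin{equation}\label{J}
J\ge\max\{1,\ e^{\zeta-\varepsilon\sigma/2}\}.
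\end{equation}

First consider \eqref{outer} with a given $h$. Fix $\eta$ so small that
$\|zBW\|\le\frac14\|W\|$. Apply \eqref{basic} to the components of $W$ in the
eigenbasis, and to the equation $w_\zeta=(1+z)W_2$. This gives
\[
E'+\tfrac54E+E_1\le C_0\Gamma\|W\|+C_0\|h\|,\qquad C_0=C_0(n).
\]
If $D\ge2C_0$, we multiply by $J$ and integrate to get
\begin{equation}\label{lin}
\tn W:=\sup JE+\int J\big((1+D\Gamma)E+E_1\big)d\zeta
\le C_1\Big(E(0)+\int J\|h\|\,d\zeta\Big),
\end{equation}
where $C_1=C_1(n)$.

Next, $\|r^2\|\le\rho_0^2e^{-\ell}$. Therefore
\[
\sigma\ell\|r^2\|\le\rho_0^2\Gamma,\qquad
\sigma\|r^2\|\,\|w_z\|\le\rho_0^2e^{-L/4}E_1 .
\]
On the ball $\tn W\le\delta$ we have $\sup\|W\|\le\delta$ and
$\int E_1\le\delta$, by \eqref{J}. So on this ball
\[
\int J\|h(W)-h(\tilde W)\|\,d\zeta
\le C_2\Big(\delta+\frac{\rho_0^2}D+\rho_0^2e^{-L/4}\Big)\tn{W-\tilde W},
\qquad C_2=C_2(n).
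\]
Also $h(0)=0$.

Choose $\delta=\delta(n)$ so small that $C_1C_2\delta\le\frac14$ and
$\|w\|\le\kappa/2$ on the ball. By Lemma 4.1 and Step 1, we can choose
$\rho_0$ so that $C_1E(0)\le\delta/2$ for all large $\sigma$. Then choose $D$
and $L$ to satisfy the earlier requirements and
$C_1C_2\rho_0^2(D^{-1}+e^{-L/4})\le\frac14$. By \eqref{lin}, the contraction
principle gives a solution of \eqref{outer} with $\tn W\le\delta$.

\medskip\noindent\emph{Step 3: patching.} For real $|z|<\eta$, Steps 1 and 2
give a positive solution of \eqref{f} on $0\le r\le\rho_0e^{-3L/2}$. Across
the curve $r=\rho_0\lambda$, the functions $f$ and $f_r$ are continuous. Hence
so are $f_t$ and, by the equation, $f_{rr}$. By \eqref{inner}, $S/\rho$ and
$S_\rho$ extend continuously to $\rho=0$. So $f(|x|,t)$ is a classical
solution, on a disc, of a parabolic equation with analytic nonlinearity. It is
therefore smooth, and real analytic in $x$ \cite{Fr}.

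Write $f=\sum f_j(t)r^{2j}$ near $r=0$. Equation \eqref{f} expresses $4j^2f_j$
in terms of $f_0,\dots,f_{j-1}$ and $\dot f_{j-1}$. Thus $f_0=\lambda$
determines $f$, and the solutions for different $\sigma$ agree where their
time intervals overlap. Together they define one solution for all small $-t>0$.
Put $r_0=\rho_0e^{-2L}$.

\medskip\noindent\emph{Step 4: estimates.} At a given time $t$, take
$\sigma=-1/t$ and $z=0$. For $r\ge\rho_0\lambda$ we have
$e^{-\zeta}=\rho_0\lambda/r$. So \eqref{J} gives
$|W|+|w_z|\le C\lambda^{1-\varepsilon/2}/r$. Together with Step 1, this gives
\begin{gather*}
|f_t|\le C\sigma^2\lambda^{1-\varepsilon/2},\qquad
|f-\kappa r|\le C\lambda^{1-\varepsilon/2},\\
C^{-1}(r+\lambda)\le f\le C(r+\lambda),\qquad |f_r|\le\frac{Cr}{r+\lambda}.
\end{gather*}
Hence $|H|\le|f_t|\le\lambda^{1-\varepsilon}$ for small $-t$.

The principal curvatures in the directions of rotation have modulus at most
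$|f_r|/r$ or $1/f$. The remaining one is determined by these and by $H$. So
$|A|\le C/(r+\lambda)$, while $|A|\ge1/\lambda$ at $r=0$. This proves (1). It
also proves (2), because
\[
\int|H|^p|A|^qd\mu\le C\int_0^{r_0}(r+\lambda)^{(1-\varepsilon)p-q+n-1}dr .
\]

Finally, $\kappa r$ also solves \eqref{f}. By interior estimates, all
derivatives of $f-\kappa r$ tend to zero on compact subsets of $(0,r_0]$.
Since $\lambda^{1-\varepsilon/2}=o(\sqrt{-t})$, the parabolic rescalings at
the origin converge to the cone with multiplicity one. This proves (3).\epf

The hypersurfaces in Theorem 1.2 are closed but not embedded. Those in Theorem
1.3 are embedded but not closed. The following case of the extension problem
remains.

\st{Open question} Let $3\le n\le6$. Must $H$ be unbounded at the first
singular time of a closed embedded flow in $\R^{n+1}$? By Theorem 1.3, a proof
cannot use only a neighborhood of the singular point.

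\end{document}
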